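\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}

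\title{Entropy contraction and Poincar\'e inequalities in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Markov operators acting on functions with values in a Banach space $E$, assuming only a scalar entropy inequality. We show that if $E$ has unconditional martingale differences (UMD) and $1<p<\infty$, then every centered $E$-valued function $F(X)$ satisfies
$\|\EE[F(X)\,|\,Y]\|_p\le C\eta^\theta\|F(X)\|_p$.
Here $\eta$ is the entropy contraction coefficient of the pair $(X,Y)$, and $C,\theta>0$ depend only on $E$ and $p$. Consequently, a scalar modified logarithmic Sobolev inequality implies a spectral gap with values in every UMD space, with no assumption of product structure, curvature or reversibility. For UMD targets, this extends the implication from Rademacher type to Enflo type to all finite reversible chains with entropy decay. For UMD targets of type~2, it extends Pisier's Gaussian inequality to all smooth measures satisfying a logarithmic Sobolev inequality.
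\end{abstract}
\maketitle

\section{Introduction}

Let $(P_t)_{t\ge0}$ be a Markov semigroup on a measurable space $S$, with invariant probability measure $\mu$. For a bounded function $f\ge0$ we write $\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$. The semigroups considered in this paper are those for which, for some $\alpha>0$,
\begin{equation}\label{e.decay}
\Ent_\mu(P_tf)\le e^{-\alpha t}\,\Ent_\mu f\qquad\text{for all $t\ge0$ and all bounded $f\ge0$}.
\end{equation}
This is the integrated form of the modified logarithmic Sobolev inequality. It holds for the Ornstein--Uhlenbeck semigroup and on the discrete cube. It also holds, with the optimal order of $\alpha$, for the basis exchange walk of any matroid \cite{CGM} and for the Glauber dynamics of many spin systems \cite{CLV}.

For any Banach space $E$, the operator $P_t$ acts as a contraction on $L_p(\mu;E)$. Since \eqref{e.decay} involves real functions only, two questions arise.
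\begin{enumerate}[(I)]
\item For which $E$ does \eqref{e.decay} imply
\[
\|P_tF-\mu(F)\|_{L_p(\mu;E)}\le Ce^{-c\alpha t}\|F-\mu(F)\|_{L_p(\mu;E)},
\]
with constants depending only on $E$ and $p\in(1,\infty)$?
\item For which $E$ does \eqref{e.decay} imply the $E$-valued Poincar\'e inequalities that are known on the cube and in Gaussian space?
\end{enumerate}

We show that the implication in (I) holds for every UMD space (Corollary \ref{c.semigroup}). This is a special case of an estimate for conditional expectations between two arbitrary random variables (Theorem \ref{t.main}). Concerning (II), we obtain a nonlinear spectral gap in every UMD space for every entropy contracting kernel (Theorem \ref{t.gap}). If $E$ is UMD and has Rademacher type $r$, then every finite reversible chain with jump rates $Q$ which satisfies \eqref{e.decay} obeys the Enflo type inequality
\[
\int\|F-\mu(F)\|^r\,d\mu\le\frac{C}{\alpha}\sum_{x\ne y}\mu(x)Q(x,y)\|F(x)-F(y)\|^r
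\]
(Theorem \ref{t.enflo}). For $r=2$ there is a corresponding inequality on $\RR^n$ (Theorem \ref{t.pisier}).

Both questions are well understood on the cube and in Gaussian space. There the decay in (I) holds exactly when $E$ has nontrivial type, as a consequence of Pisier's theorem on holomorphic semigroups \cite{P82}. The Gaussian Poincar\'e inequality for general $E$ is proved in \cite{P86}. On the cube, Naor and Schechtman \cite{NS} showed that Rademacher type implies Enflo type for UMD spaces (see also \cite{Es}), and Ivanisvili, van Handel and Volberg \cite{IHV} removed the UMD assumption. These proofs rest on independence of coordinates or on an explicit formula for the semigroup. Neither is available under \eqref{e.decay}.

For general semigroups, the earlier results that we know transfer the scalar spectral gap to $E$ through a link between $E$ and Hilbert space. The link may be a uniform embedding of the unit ball, as in the work of Matou\v{s}ek \cite{Ma} and Ozawa \cite{Oz}. It may also be a representation of $E$ as a subquotient of a complex interpolation space with a Hilbert endpoint \cite{P10}. This covers the classical UMD spaces. It does not follow from the UMD property by any known argument; whether UMD spaces have a Hilbert endpoint is a question of Rubio de Francia \cite{RdF}. Question (I) is the entropy counterpart of the questions in \cite{La,P10,MN} on transferring a spectral gap to all uniformly convex spaces. We have not seen it stated in this form. For matrices, the passage from scalar to matrix functional inequalities is studied by Huang and Tropp \cite{HT}. Ercan \cite{Er} derives matrix concentration from a matrix-valued entropy inequality, which is a stronger input than \eqref{e.decay}. To our knowledge, the present result is the first that treats all UMD spaces and all semigroups satisfying \eqref{e.decay} together.

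Our proof constructs the martingales to which the UMD property is applied. To bound $\EE\langle F(X),G(Y)\rangle$, we grow from each of $X$ and $Y$ a tree of conditionally independent resamplings. Each tree carries a decreasing filtration, obtained by observing only vertices which are far from the root in a weighted sense. Entropy contraction shows that these filtrations forget the root. This step adapts the information recursion used for broadcasting on trees \cite{EKPS,GP}. We then expand $F(X)$ and $G(Y)$ into martingale differences and sum the resulting double series along diagonals with the help of random signs, as in Figiel's treatment of singular integrals \cite{Fi}. The weights are chosen so that the finer of two martingale differences is always orthogonal to many conditionally independent copies of the coarser one. Averaging over these copies makes each diagonal small. The passage from decay to Poincar\'e inequalities uses the forward and backward martingales of Lyons and Zheng \cite{LZ}, in the manner of \cite{NPSS}.

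We do not obtain a full characterization in (I). Nontrivial type is necessary (Remark \ref{r.type}) and UMD is sufficient, and we do not decide the spaces in between. We also make no claim when \eqref{e.decay} is weakened to a spectral gap. Finally, our constants depend on the UMD constant of $E$, so they do not give subgaussian matrix concentration with the optimal dependence on the size of the matrices.

Section \ref{s.pre} collects facts on UMD spaces and mutual information. The trees are constructed in Section \ref{s.tree}, and the diagonal sums are estimated in Section \ref{s.diag}. Section \ref{s.main} contains the main theorem, and Section \ref{s.poincare} contains the Poincar\'e inequalities.

\section{Preliminary}\label{s.pre}

Banach spaces are real and logarithms are natural. We fix $p\in(1,\infty)$, put $p'=p/(p-1)$, and denote Bochner norms by $\|\cdot\|_p$. The following assumption is in force unless the contrary is stated.

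\begin{hypothesis}\label{h.umd}
$E$ is a UMD space. That is, there is $\beta<\infty$ such that
\[
\Big\|\sum_n\eps_nd_n\Big\|_p\le\beta\Big\|\sum_nd_n\Big\|_p
\]
for all finite martingale difference sequences $(d_n)$ in $L_p(E)$ and all signs $\eps_n=\pm1$.
\end{hypothesis}

A Banach space $Z$ has type $r\in[1,2]$ if
\[
\EE\Big\|\sum_j\eps_jz_j\Big\|^r\le T^r\sum_j\|z_j\|^r
\]
for some $T$ and all finite sequences $(z_j)$ in $Z$, where the $\eps_j$ are independent uniform signs. We use the following standard facts, for which see \cite{HNVW1,HNVW2}. The UMD property does not depend on $p\in(1,\infty)$. It passes from $E$ to $E^*$. It implies type $r$ for some $r>1$.

\begin{lemma}\label{l.umd}
There are $\beta,\tau\ge1$ and $\theta\in(0,\frac12]$, depending only on $E$ and $p$, such that the following holds for $(Z,q)=(E,p)$ and for $(Z,q)=(E^*,p')$.
\begin{enumerate}[(i)]
\item If $(d_n)$ is a finite martingale difference sequence in $L_q(Z)$ and $\lambda_n\in[-1,1]$, then
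\[
\Big\|\sum_n\lambda_nd_n\Big\|_q\le\beta\Big\|\sum_nd_n\Big\|_q.
\]
\item If $H_1,\dots,H_m\in L_q(Z)$ are i.i.d.\ conditionally on a $\sigma$-field $\cG$, then
\[
\Big\|\frac1m\sum_{j=1}^mH_j-\EE[H_1\,|\,\cG]\Big\|_q\le2\tau m^{-\theta}\|H_1\|_q.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the UMD property of $E$ and $E^*$ by convexity in $(\lambda_n)$.

For (ii), choose $r\in(1,\min(p,p')]$ such that both $E$ and $E^*$ have type $r$, and set $\theta=1-1/r$. By Kahane's inequality there is $\tau\ge1$ such that, for both choices of $(Z,q)$,
\[
\Big(\EE\Big\|\sum_j\eps_jz_j\Big\|^q\Big)^{1/q}\le\tau\Big(\sum_j\|z_j\|^r\Big)^{1/r}.
\]
Let $(H_j')$ be a conditionally independent copy of $(H_j)$ given $\cG$, and take the signs independent of everything else. Jensen's inequality and conditional symmetry give
\[
\Big\|\sum_j\big(H_j-\EE[H_1\,|\,\cG]\big)\Big\|_q
\le\Big\|\sum_j\eps_j(H_j-H_j')\Big\|_q
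\le2\tau\Big\|\Big(\sum_j\|H_j\|^r\Big)^{1/r}\Big\|_q.
\]
By the triangle inequality in $L_{q/r}$, the last expression is at most $2\tau m^{1/r}\|H_1\|_q$.
\end{proof}

\begin{definition}\label{d.eta}
Let $X,Y$ be random variables on a common probability space, with values in arbitrary measurable spaces. We denote by $\eta_{X\to Y}\in[0,1]$ the least constant such that
\[
\Ent\big(\EE[f(X)\,|\,Y]\big)\le\eta_{X\to Y}\,\Ent\big(f(X)\big)
\]
for all bounded measurable $f\ge0$. We set
\[
\eta(X,Y)=\sqrt{\eta_{X\to Y}\,\eta_{Y\to X}}\,.
\]
\end{definition}

\begin{example}\label{ex.semigroup}
Suppose that \eqref{e.decay} holds and that $(Y,X)$ has law $\mu(dy)P_t(y,dx)$. Then $\eta_{X\to Y}\le e^{-\alpha t}$, and hence $\eta(X,Y)\le e^{-\alpha t/2}$. If $P_t$ is reversible, then $\eta(X,Y)\le e^{-\alpha t}$.
\end{example}

For random variables with finitely many values, $\mathsf H$ denotes Shannon entropy and $I$ denotes mutual information. The next lemma is classical.

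\begin{lemma}\label{l.info}\leavevmode
\begin{enumerate}[(i)]
\item If $X'$ is a function of $X$ and $Y'$ is a function of $Y$, then $\eta(X',Y')\le\eta(X,Y)$.
\item Let $U,X,Y$ take finitely many values, with $U$ and $Y$ conditionally independent given $X$. Then $I(U;Y)\le\eta_{X\to Y}\,I(U;X)$.
\item Let $X,U_1,\dots,U_s$ take finitely many values, with $U_1,\dots,U_s$ conditionally independent given $X$. Then $I(X;U_1,\dots,U_s)\le\sum_jI(X;U_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because conditional expectations do not increase $\Ent$.

For (ii), put $f_u(x)=\PP(U=u\,|\,X=x)$. Then $\PP(U=u\,|\,Y)=\EE[f_u(X)\,|\,Y]$, so that
\[
I(U;Y)=\sum_u\Ent\big(\EE[f_u(X)\,|\,Y]\big)\le\eta_{X\to Y}\sum_u\Ent\big(f_u(X)\big)=\eta_{X\to Y}\,I(U;X).
\]

For (iii), the left-hand side equals $\mathsf H(U_1,\dots,U_s)-\sum_j\mathsf H(U_j\,|\,X)$, and $\mathsf H$ is subadditive.
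\end{proof}

\textbf{Convention:} from now on, $\beta$, $\tau$ and $\theta$ are the constants of Lemma \ref{l.umd}.

\section{Loss of information on a weighted tree}\label{s.tree}

In this section and the next, $X$ and $Y$ take finitely many values. We fix positive numbers $\eta_1\ge\eta_{X\to Y}$ and $\eta_2\ge\eta_{Y\to X}$, and we assume that $k\ge1$ is an integer with
\begin{equation}\label{e.k}
6k\sqrt{\eta_1\eta_2}\le1.
\end{equation}

Let $\TT$ be the set of finite words in the letters $1,2,\dots$, including the empty word $\emptyset$. We regard $\TT$ as a tree in which the children of $v$ are $v1,v2,\dots$. Define a Markov chain $\xi=(\xi_v)_{v\in\TT}$ indexed by this tree as follows. The root is $\xi_\emptyset=X$. Given all generations up to the $r$-th, the variables $\xi_{vj}$ with $|v|=r$ and $j\ge1$ are independent, and $\xi_{vj}$ has law
\[
\PP(Y\in\cdot\,|\,X=\xi_v)\quad\text{if $r$ is even},\qquad
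\PP(X\in\cdot\,|\,Y=\xi_v)\quad\text{if $r$ is odd}.
\]
Define $\zeta=(\zeta_v)_{v\in\TT}$ in the same way with the roles of $X$ and $Y$ exchanged, so that $\zeta_\emptyset=Y$. The two chains are grown from their roots with independent randomness, which is also independent of $(X,Y)$.

Write $\xi^{(j)}=(\xi_{jv})_{v\in\TT}$ for the $j$-th branch of $\xi$, and define $\zeta^{(j)}$ likewise. The construction gives two properties.
\begin{enumerate}[(P1)]
\item Conditionally on $X$, the families $\xi$ and $\zeta$ are independent.
\item Conditionally on $X$, the families $\zeta,\xi^{(1)},\xi^{(2)},\dots$ are i.i.d.
\end{enumerate}
Both remain true when $(X,\xi)$ and $(Y,\zeta)$ are exchanged.

We assign a weight to each letter and a height to each word by
\[
w(j)=\min\{\ell\in\{0,1,2,\dots\}:\ j\le k2^\ell\},\qquad
h(j_1\cdots j_r)=\sum_{i=1}^r\big(1-w(j_i)\big).
\]
In particular $h(\emptyset)=0$. There are $k$ letters of weight $0$, and $k2^{\ell-1}$ letters of weight $\ell\ge1$. Therefore
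\begin{equation}\label{e.weights}
\sum_{j\ge1}4^{1-w(j)}=4k\Big(1+\sum_{\ell\ge1}2^{-\ell-1}\Big)=6k.
\end{equation}
For $n\ge0$ we set
\[
\cA_n=\sigma\big(\xi_v:h(v)\ge n\big),\qquad \cB_n=\sigma\big(\zeta_v:h(v)\ge n\big).
\]
These $\sigma$-fields decrease with $n$. Moreover $X$ is $\cA_0$-measurable and $Y$ is $\cB_0$-measurable. The copy of $\cB_n$ carried by the $j$-th branch of $\xi$ is
\[
\cB^{(j)}_n=\sigma\big(\xi_{jv}:h(v)\ge n\big).
\]

The first lemma says that each filtration contains many copies of the other.

\begin{lemma}\label{l.copies}
If $n,\ell\ge0$ and $j\le k2^\ell$, then $\cB^{(j)}_{n+\ell}\subseteq\cA_{n+1}$.
\end{lemma}

\begin{proof}
We have $w(j)\le\ell$. Hence $h(v)\ge n+\ell$ implies $h(jv)=1-w(j)+h(v)\ge n+1$.
\end{proof}

Nevertheless, both filtrations forget the root. Let $\TT_{r,s}$ be the finite set of words of length at most $r$ in the letters $1,\dots,s$, and put
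\begin{align*}
a_n^{r,s}&=I\big(X;\,(\xi_v:v\in\TT_{r,s},\ h(v)\ge n)\big),\\
b_n^{r,s}&=I\big(Y;\,(\zeta_v:v\in\TT_{r,s},\ h(v)\ge n)\big).
\end{align*}

\begin{proposition}\label{p.info}
There are finite constants $A$ and $B$ such that $a_n^{r,s}\le A4^{-n}$ and $b_n^{r,s}\le B4^{-n}$ for all $n,r\ge0$ and $s\ge1$.
\end{proposition}

\begin{proof}
Put $A=M\sqrt{\eta_2}$ and $B=M\sqrt{\eta_1}$, with $M$ so large that $A\ge\mathsf H(X)$ and $B\ge\mathsf H(Y)$. This settles the case $n=0$ for all $r$ and $s$. For $n\ge1$ we fix $s$ and argue by induction on $r$. When $r=0$ no variable is observed, so both quantities vanish.

Let $r\ge1$ and $n\ge1$. The root is not observed, since $h(\emptyset)=0$. The observed variables of $\xi$ therefore split into the vectors
\[
U_j=\big(\xi_{jv}:\ v\in\TT_{r-1,s},\ h(v)\ge n-1+w(j)\big),\qquad j=1,\dots,s.
\]
These vectors are conditionally independent given $X$. Furthermore, $U_j$ and $X$ are conditionally independent given $\xi_j$, and $(X,\xi_j)$ has the law of $(X,Y)$. Lemma \ref{l.info}(ii) and (P2) give
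\[
I(X;U_j)\le\eta_2\,I(\xi_j;U_j)=\eta_2\,b^{r-1,s}_{n-1+w(j)}.
\]
Note that $n-1+w(j)\ge0$. By Lemma \ref{l.info}(iii), the induction hypothesis and \eqref{e.weights},
\[
a_n^{r,s}\le\eta_2B\sum_{j\ge1}4^{-(n-1+w(j))}=6k\eta_2B\,4^{-n}=6k\sqrt{\eta_1\eta_2}\,A4^{-n}.
\]
This is at most $A4^{-n}$ by \eqref{e.k}. In the same way, $b_n^{r,s}\le6k\eta_1A4^{-n}\le B4^{-n}$.
\end{proof}

\begin{corollary}\label{c.forget}
Let $F$ be a function on the range of $X$ with values in a Banach space. Then $\EE[F(X)\,|\,\cA_n]\to\EE F(X)$ in $L_q$ as $n\to\infty$, for every $q<\infty$. The same holds for functions of $Y$ and the $\sigma$-fields $\cB_n$.
\end{corollary}

\begin{proof}
Let $\cG$ be generated by the $\xi_v$ with $v\in\TT_{r,r}$ and $h(v)\ge n$. The inequalities of Pinsker and Jensen yield
\[
\EE\sum_x\big|\PP(X=x\,|\,\cG)-\PP(X=x)\big|\le\sqrt{2a_n^{r,r}}\le\sqrt{2A}\,2^{-n}.
\]
As $r\to\infty$ these $\sigma$-fields increase and generate $\cA_n$. By martingale convergence, the same bound holds with $\cA_n$ in place of $\cG$. This gives convergence in $L_1$. Since $F$ is bounded, convergence in $L_q$ follows. The argument for $Y$ is identical.
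\end{proof}

\begin{remark}
The constants $A$ and $B$ depend on the law of $(X,Y)$. They will not enter the final estimate, because the bound in Lemma \ref{l.umd}(i) does not depend on the length of the martingale.
\end{remark}

\section{Correlation of martingale differences}\label{s.diag}

We keep the setting of Section \ref{s.tree}. Let $F$ be an $E$-valued function on the range of $X$, and let $G$ be an $E^*$-valued function on the range of $Y$. Define
\[
F_n=\EE[F(X)\,|\,\cA_n],\quad d_n=F_n-F_{n+1},\qquad
G_n=\EE[G(Y)\,|\,\cB_n],\quad e_n=G_n-G_{n+1}.
\]
All these variables are bounded and take values in finite-dimensional subspaces. We have $F_0=F(X)$ and $G_0=G(Y)$. Read in decreasing order of the index, $(d_n)_{0\le n<N}$ and $(e_n)_{0\le n<N}$ are martingale difference sequences. Their sums are $F_0-F_N$ and $G_0-G_N$.

We can write $e_m=\varphi_m(\zeta)$, where $\varphi_m$ is a measurable function of the coordinates $v$ with $h(v)\ge m$. Set
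\[
e_m^{(j)}=\varphi_m(\xi^{(j)}).
\]
This variable is $\cB_m^{(j)}$-measurable. By (P2), the sequences $(e_m)_m,(e_m^{(1)})_m,(e_m^{(2)})_m,\dots$ are i.i.d.\ conditionally on $X$.

\begin{lemma}\label{l.replace}
For all $n,\ell\ge0$,
\begin{equation}\label{e.replace}
\EE\langle d_n,e_{n+\ell}\rangle=\EE\langle d_n,R_{n,\ell}\rangle,\qquad\text{where}\quad
R_{n,\ell}=\EE[e_{n+\ell}\,|\,X]-\frac1{k2^\ell}\sum_{j=1}^{k2^\ell}e^{(j)}_{n+\ell}.
\end{equation}
\end{lemma}

\begin{proof}
The variable $d_n$ is a function of $\xi$, and $e_{n+\ell}$ is a function of $\zeta$. By (P1),
\[
\EE\langle d_n,e_{n+\ell}\rangle=\EE\big\langle d_n,\EE[e_{n+\ell}\,|\,X]\big\rangle.
\]
For $j\le k2^\ell$, Lemma \ref{l.copies} shows that $e^{(j)}_{n+\ell}$ is $\cA_{n+1}$-measurable. Since $\EE[d_n\,|\,\cA_{n+1}]=0$, we have $\EE\langle d_n,e^{(j)}_{n+\ell}\rangle=0$ for each such $j$. Subtracting the average of these identities gives \eqref{e.replace}.
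\end{proof}

\begin{proposition}\label{p.diag}
For all integers $0\le\ell<N$,
\begin{equation}\label{e.diag}
\Big|\sum_{n=0}^{N-1-\ell}\EE\langle d_n,e_{n+\ell}\rangle\Big|
\le2\tau\beta^2(k2^\ell)^{-\theta}\,\|F_0-F_N\|_p\,\|G_0-G_N\|_{p'}.
\end{equation}
The same bound holds with $\langle d_{n+\ell},e_n\rangle$ in place of $\langle d_n,e_{n+\ell}\rangle$.
\end{proposition}

\begin{proof}
All sums over $n$ below run from $0$ to $N-1-\ell$. Let $\EE_\eps$ denote the average over all choices of signs $(\eps_n)$. By Lemma \ref{l.replace} and the orthogonality of the signs,
\begin{equation}\label{e.signs}
\sum_n\EE\langle d_n,e_{n+\ell}\rangle
=\EE_\eps\,\EE\Big\langle\sum_n\eps_nd_n,\ \sum_n\eps_nR_{n,\ell}\Big\rangle.
\end{equation}

Fix the signs. Lemma \ref{l.umd}(i) gives
\[
\Big\|\sum_n\eps_nd_n\Big\|_p\le\beta\|F_0-F_N\|_p.
\]
Put $H_j=\sum_n\eps_ne^{(j)}_{n+\ell}$. These variables are i.i.d.\ conditionally on $X$, and
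\[
\sum_n\eps_nR_{n,\ell}=\EE[H_1\,|\,X]-\frac1{k2^\ell}\sum_{j=1}^{k2^\ell}H_j.
\]
Moreover $H_1$ has the law of $\sum_n\eps_ne_{n+\ell}$. Applying both parts of Lemma \ref{l.umd} in $E^*$, we obtain
\[
\Big\|\sum_n\eps_nR_{n,\ell}\Big\|_{p'}\le2\tau(k2^\ell)^{-\theta}\|H_1\|_{p'}
\le2\tau\beta(k2^\ell)^{-\theta}\|G_0-G_N\|_{p'}.
\]
Now \eqref{e.diag} follows from \eqref{e.signs} and H\"older's inequality.

For the second assertion, exchange $(X,\xi,F,E,p)$ with $(Y,\zeta,G,E^*,p')$. The construction of Section \ref{s.tree} and Lemma \ref{l.umd} are both symmetric under this exchange.
\end{proof}

\begin{corollary}\label{c.bilinear}
If $\EE F(X)=0$ and $\EE G(Y)=0$, then
\[
|\EE\langle F(X),G(Y)\rangle|\le\frac{8\tau\beta^2}{\theta}\,k^{-\theta}\,\|F(X)\|_p\,\|G(Y)\|_{p'}.
\]
\end{corollary}

\begin{proof}
We have
\[
\EE\langle F_0-F_N,G_0-G_N\rangle=\sum_{n,m=0}^{N-1}\EE\langle d_n,e_m\rangle.
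\]
Group the terms according to the value of $m-n$ and apply Proposition \ref{p.diag} to each group. This gives
\[
|\EE\langle F_0-F_N,G_0-G_N\rangle|\le\frac{4\tau\beta^2k^{-\theta}}{1-2^{-\theta}}\,\|F_0-F_N\|_p\,\|G_0-G_N\|_{p'}.
\]
By Corollary \ref{c.forget}, $F_N\to0$ in $L_p$ and $G_N\to0$ in $L_{p'}$. It remains to let $N\to\infty$ and to use $1-2^{-\theta}\ge\theta/2$.
\end{proof}

\section{Contraction of conditional expectations}\label{s.main}

We now remove the assumption that $X$ and $Y$ take finitely many values.

\begin{theorem}\label{t.main}
Let $E$ be a UMD space, let $1<p<\infty$, and put $C_0=56\tau\beta^2/\theta$. For all random variables $X,Y$ and every $F(X)\in L_p(E)$ with $\EE F(X)=0$,
\begin{equation}\label{e.main}
\big\|\EE[F(X)\,|\,Y]\big\|_p\le C_0\,\eta(X,Y)^\theta\,\|F(X)\|_p.
\end{equation}
\end{theorem}

\begin{proof}
Centered simple functions are dense among centered functions in $L_p(E)$, so we may assume that $F$ is simple. Simple $E^*$-valued functions are norming for $L_p(E)$. It therefore suffices to prove that
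\begin{equation}\label{e.dual}
|\EE\langle F(X),G(Y)\rangle|\le C_0\,\eta(X,Y)^\theta\,\|F(X)\|_p\,\|G(Y)\|_{p'}
\end{equation}
for every simple $G$. By Lemma \ref{l.info}(i), we may replace $X$ by $F(X)$ and $Y$ by $G(Y)$. Thus we may assume that $X$ and $Y$ take finitely many values.

Take positive $\eta_1\ge\eta_{X\to Y}$ and $\eta_2\ge\eta_{Y\to X}$, and put $\eta=\sqrt{\eta_1\eta_2}$. We first prove \eqref{e.dual} with $\eta$ in place of $\eta(X,Y)$. If $\eta>1/6$, then $C_0\eta^\theta\ge1$ and H\"older's inequality suffices.

If $\eta\le1/6$, let $k=\lfloor1/(6\eta)\rfloor$. Then \eqref{e.k} holds and $k\ge1/(12\eta)$. Replacing $G$ by $G-\EE G(Y)$ leaves the left-hand side of \eqref{e.dual} unchanged and at most doubles $\|G(Y)\|_{p'}$. Corollary \ref{c.bilinear} then gives
\[
|\EE\langle F(X),G(Y)\rangle|\le\frac{16\tau\beta^2}{\theta}(12\eta)^\theta\,\|F(X)\|_p\,\|G(Y)\|_{p'}.
\]
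Since $\theta\le1/2$, we have $16\cdot12^\theta\le56$. We conclude by letting $\eta_1\downarrow\eta_{X\to Y}$ and $\eta_2\downarrow\eta_{Y\to X}$.
\end{proof}

Combining the theorem with Example \ref{ex.semigroup} answers question (I) for UMD spaces.

\begin{corollary}\label{c.semigroup}
Let $E$ be a UMD space and let $1<p<\infty$. If $(P_t)$ satisfies \eqref{e.decay}, then for all $F\in L_p(\mu;E)$ and $t\ge0$,
\[
\|P_tF-\mu(F)\|_p\le C_0\,e^{-\theta\alpha t/2}\,\|F-\mu(F)\|_p.
\]
If $(P_t)$ is reversible, then $\theta/2$ may be replaced by $\theta$.
\end{corollary}

\begin{remark}\label{r.type}
(i) If $E$ is a Hilbert space and $p=2$, one can take $\theta=1/2$. Up to the constant, \eqref{e.main} is then the inequality of Ahlswede and G\'acs \cite{AG} between maximal correlation and entropy contraction. A pair of correlated Gaussian variables shows that the exponent $1/2$ is optimal in this case.

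(ii) Corollary \ref{c.semigroup} fails for every Banach space of trivial type. Indeed, let $\mu$ be uniform on $S=\{-1,1\}^n$, and let $P_t$ resample each coordinate at rate one. Then \eqref{e.decay} holds with $\alpha=2$ for every $n$. The function $F(x)=\delta_x-\mu\in\ell_1(S)$ is centered and satisfies $\|F(x)\|\le2$. For fixed $t$, the law of large numbers gives
\[
\|P_tF(x)\|=\|P_t(x,\cdot)-\mu\|_{\ell_1}\longrightarrow2\qquad(n\to\infty),
\]
and this quantity does not depend on $x$. By the Maurey--Pisier theorem (see \cite{HNVW2}), a space of trivial type contains every $\ell_1^N$ almost isometrically. Hence no decay uniform in $n$ is possible in such a space.
\end{remark}

\section{Poincar\'e inequalities}\label{s.poincare}

In this section $C$ denotes a constant which depends only on $E$ and on the exponent in the statement. We use the following observation several times. If $F$ is centered and $P$ is an operator with $\|PF\|_p\le\frac12\|F\|_p$, then
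\begin{equation}\label{e.half}
\|F\|_p\le2\|F-PF\|_p.
\end{equation}

\subsection{Markov chains}

\begin{theorem}\label{t.gap}
Let $E$ be a UMD space and let $1<p<\infty$. Let $K$ be a Markov kernel with invariant probability measure $\mu$. Suppose that $\Ent_\mu(Kf)\le(1-\gamma)\Ent_\mu f$ for some $\gamma\in(0,1]$ and all bounded $f\ge0$. Then for all $F\in L_p(\mu;E)$,
\[
\iint\|F(x)-F(y)\|^p\,\mu(dx)\mu(dy)\le\Big(\frac C\gamma\Big)^p\iint\|F(x)-F(y)\|^p\,\mu(dx)K(x,dy).
\]
\end{theorem}

\begin{proof}
We may assume that $\mu(F)=0$. Let $(X_n)$ be the stationary chain with kernel $K$. Then $\eta(X_n,X_0)\le e^{-\gamma n/2}$. For $n=\lceil2\log(2C_0)/(\theta\gamma)\rceil$, Theorem \ref{t.main} gives $\|K^nF\|_p\le\frac12\|F\|_p$. By \eqref{e.half}, Jensen's inequality and stationarity,
\[
\|F\|_p\le2\|F(X_0)-F(X_n)\|_p\le2n\|F(X_0)-F(X_1)\|_p.
\]
The left-hand side in the statement is at most $(2\|F\|_p)^p$, and the result follows.
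\end{proof}

For reversible processes, the triangle inequality in this proof can be replaced by a martingale estimate. The next lemma is a continuous-time form of the argument in \cite{LZ,NPSS}.

\begin{lemma}\label{l.lz}
Let $E$ be a UMD space of type $r\in(1,2]$. Let $(X_t)$ be a stationary reversible Markov process with generator $\cL$, whose semigroup satisfies \eqref{e.decay}. Let $F$ take values in a finite-dimensional subspace of $E$, with $F$ and $\cL F$ bounded. Assume that
\[
M_t=F(X_t)-F(X_0)-\int_0^t\cL F(X_s)\,ds
\]
is a martingale, and that $D=\lim_{t\downarrow0}t^{-1}\EE\|M_t\|^r$ exists. Then
\[
\|F-\mu(F)\|_r^r\le\frac C\alpha\,D.
\]
\end{lemma}

\begin{proof}
Assume that $\mu(F)=0$. Apply Corollary \ref{c.semigroup} with $p=r$ at time $T=\log(2C_0)/(\theta\alpha)$. By \eqref{e.half} and Jensen's inequality,
\begin{equation}\label{e.T}
\|F\|_r\le2\|F(X_T)-F(X_0)\|_r.
\end{equation}
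By reversibility, the variable
\[
\widehat M=F(X_0)-F(X_T)-\int_0^T\cL F(X_{T-s})\,ds
\]
has the same law as $M_T$. Since $M_T-\widehat M=2(F(X_T)-F(X_0))$, we get
\begin{equation}\label{e.M}
\|F(X_T)-F(X_0)\|_r\le\|M_T\|_r.
\end{equation}

The UMD property with exponent $r$ allows us to insert random signs in a sum of martingale differences. Together with type $r$, this gives
\[
\EE\Big\|\sum_i\Delta_i\Big\|^r\le C\sum_i\EE\|\Delta_i\|^r
\]
for every finite $E$-valued martingale difference sequence $(\Delta_i)$. Apply this to the increments of $M$ over $n$ equal subintervals of $[0,T]$. By stationarity,
\[
\EE\|M_T\|^r\le Cn\,\EE\|M_{T/n}\|^r\longrightarrow CTD\qquad(n\to\infty).
\]
The lemma now follows from \eqref{e.T}, \eqref{e.M} and the choice of $T$.
\end{proof}

\begin{theorem}\label{t.enflo}
Let $E$ be a UMD space of type $r\in(1,2]$. Let $Q$ be the rate matrix of a Markov chain on a finite set $S$, reversible with respect to $\mu$, whose semigroup satisfies \eqref{e.decay}. Then for all $F:S\to E$,
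\begin{equation}\label{e.enflo}
\int\|F-\mu(F)\|^r\,d\mu\le\frac C\alpha\sum_{x\ne y}\mu(x)Q(x,y)\|F(x)-F(y)\|^r.
\end{equation}
\end{theorem}

\begin{proof}
For $x\ne y$ we have $\PP(X_0=x,X_t=y)=t\mu(x)Q(x,y)+O(t^2)$ as $t\downarrow0$. The integral in $M_t$ is $O(t)$, which is $o(t^{1/r})$ because $r>1$. Hence the limit $D$ in Lemma \ref{l.lz} exists and equals the sum in \eqref{e.enflo}.
\end{proof}

\begin{remark}
On the cube, \eqref{e.enflo} is the theorem of Naor and Schechtman \cite{NS}. Applied there to linear functions, it is the definition of type $r$. The type assumption in Theorem \ref{t.enflo} is therefore necessary.
\end{remark}

\subsection{Measures on $\RR^n$}

Let $g_1,\dots,g_n$ be independent standard Gaussian variables. For a differentiable function $F:\RR^n\to E$ we write
\[
\|\nabla F(x)\|_g^2=\EE\Big\|\sum_{i=1}^ng_i\,\partial_iF(x)\Big\|^2.
\]

\begin{theorem}\label{t.pisier}
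Let $E$ be a UMD space of type $2$. Let $\mu=e^{-V}dx$ be a probability measure on $\RR^n$, with $V$ smooth, such that
\begin{equation}\label{e.lsi}
\Ent_\mu(f^2)\le\frac2\alpha\int|\nabla f|^2\,d\mu\qquad\text{for all }f\in C_c^\infty(\RR^n).
\end{equation}
Then every $C^1$ function $F\in L_2(\mu;E)$ with values in a finite-dimensional subspace of $E$ satisfies
\begin{equation}\label{e.pisier}
\int\|F-\mu(F)\|^2\,d\mu\le\frac C\alpha\int\|\nabla F\|_g^2\,d\mu,
\end{equation}
where $C$ depends only on $E$. If in addition $\|\nabla F\|_g\le1$ everywhere, then for all $s\ge0$,
\begin{equation}\label{e.tail}
\mu\Big(\|F-\mu(F)\|\ge\sqrt{C/\alpha}+s\Big)\le e^{-\alpha s^2/2}.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that the right-hand side of \eqref{e.pisier} is finite. By cutting off and mollifying, it is enough to prove \eqref{e.pisier} for smooth $F$ with compact support.

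Consider the diffusion
\[
dX_t=-\nabla V(X_t)\,dt+\sqrt2\,dB_t,\qquad X_0\sim\mu,
\]
where $B$ is a standard Brownian motion independent of $X_0$. It does not explode and is reversible. By \eqref{e.lsi}, its semigroup satisfies \eqref{e.decay} with $2\alpha$ in place of $\alpha$. For these facts see \cite[Chapters 3 and 5]{BGL}.

By It\^o's formula, the martingale of Lemma \ref{l.lz} is
\[
M_t=\sqrt2\sum_{i=1}^n\int_0^t\partial_iF(X_s)\,dB^i_s.
\]
The range of $F$ is finite-dimensional, and $\nabla F$ is bounded and continuous. The It\^o isometry for any Euclidean norm on that range shows that
\[
t^{-1/2}\Big(M_t-\sqrt2\sum_{i=1}^n\partial_iF(X_0)B^i_t\Big)\longrightarrow0\quad\text{in }L_2(E)\text{ as }t\downarrow0.
\]
Hence $D=2\int\|\nabla F\|_g^2\,d\mu$, and Lemma \ref{l.lz} with $r=2$ gives \eqref{e.pisier}.

For \eqref{e.tail}, let $u\in\RR^n$ be a unit vector. Conditioning on $\sum_iu_ig_i$ shows that $\|\partial_uF\|\le\|\nabla F\|_g$. The real function $\|F-\mu(F)\|$ is therefore $1$-Lipschitz, and its mean is at most $\sqrt{C/\alpha}$ by \eqref{e.pisier}. By Herbst's argument \cite[Section 5.4]{BGL}, \eqref{e.lsi} implies that $\mu(f\ge\mu(f)+s)\le e^{-\alpha s^2/2}$ for every $1$-Lipschitz $f$. This yields \eqref{e.tail}.
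\end{proof}

\end{document}
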